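\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\NN}{{\mathbf N}}
\newcommand{\Hess}{{\operatorname{D}}^2}
\newcommand{\Dif}{\operatorname{D}\!}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bd}{\operatorname{bd}}
\renewcommand{\d}{\,\mathrm{d}}

\begin{document}

\title[Weyl's Principle without Smoothness]{Weyl's Principle for Sets of Positive Reach\\ and Delta-Convex Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The curvature measures of a set of positive reach are shown to depend only on its length metric. This extends Weyl's tube theorem to the sets studied by Federer. The same is proved for delta-convex submanifolds of any codimension with a one-sided curvature bound in the sense of Aleksandrov, and in particular for arbitrary pieces of convex hypersurfaces. The isometries are not assumed to be differentiable. The proofs use a representation of curvature measures as functional intrinsic volumes and an ultrahyperbolic equation satisfied by the graph of an isometry.
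\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

The intrinsic volumes $V_0,\dots,V_n$ are the basic invariants of integral geometry. By Hadwiger's theorem, they span the continuous, rigid motion invariant valuations on convex bodies in $\R^n$, and the Cauchy--Kubota formulas express them as mean volumes of projections (see \cite{Schneider}). Federer \cite{Federer} localized them and extended them to a class that contains both convex bodies and smooth submanifolds. A compact set $A\subset\R^n$ has \emph{positive reach} if, for some $R>0$, every $x$ with $\dist(x,A)<R$ has a unique nearest point $p_A(x)$ in $A$. The supremum of these $R$ is the \emph{reach} of $A$. The \emph{curvature measures} of $A$ are the signed measures defined by
\[
V_n\big(\{x\colon \dist(x,A)\le s,\ p_A(x)\in\beta\}\big)=\sum_{k=0}^n\kappa_{n-k}\,s^{n-k}\,C_k(A,\beta)
\]
for Borel sets $\beta$ and $0\le s<R$. Here $\kappa_j$ is the volume of the unit ball $B^j$ of $\R^j$. We set $V_k(A):=C_k(A,\R^n)$, and $C_k(A,\cdot):=0$ for $k>n$.

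These definitions use the position of $A$ in space. Weyl discovered that for smooth manifolds the result does not depend on it.

\begin{theorem}[Weyl \cite{Weyl}]\label{weyl}
The curvature measures of a smooth submanifold of $\,\R^n$ are determined by its Riemannian metric.
\end{theorem}

\noindent
This statement, known as Weyl's principle, contains the Theorema Egregium and is the reason why intrinsic volumes exist on Riemannian manifolds (see \cite{Alesker,FuWannerer}). It also holds for piecewise flat spaces \cite{CMS} and for tame stratified sets \cite{BK}. In each of these cases there is an explicit intrinsic formula, in terms of curvature tensors of strata and of angles.

A set of positive reach need not have such a stratification, and its curvature measures may have Cantor parts. It is an old question, usually traced to \cite{Federer}, whether they are nevertheless intrinsic. To our knowledge it has remained open. We give an affirmative answer.

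By an \emph{isometry} between subsets of Euclidean spaces we mean a homeomorphism that preserves the length of every curve. Let $U\subseteq A$ and $V\subseteq B$ be relatively open. We say that $\Psi\colon U\to V$ \emph{preserves curvature measures} if
\[
C_k(A,\beta)=C_k(B,\Psi(\beta))
\]
for every $k\ge0$ and every Borel set $\beta$ whose closure is a compact subset of $U$.

\begin{theorem}\label{reach}
Let $A\subset\R^n$ and $B\subset\R^m$ be compact sets of positive reach. Every isometry between relatively open subsets of $A$ and $B$ preserves curvature measures. In particular, if $A$ and $B$ are isometric, then $V_k(A)=V_k(B)$ for every $k$.
\end{theorem}

Our approach passes from sets to functions. Colesanti, Ludwig and Mussnig \cite{CLM1,CLM2} introduced and characterized the \emph{functional intrinsic volumes}. On smooth, super-coercive convex functions these are given by
\begin{equation}\label{fiv}
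\int_{\R^n}\zeta(|\nabla u(x)|)\,[\Hess u(x)]_{n-k}\d x,
\end{equation}
where $[\,\cdot\,]_j$ is the $j$th elementary symmetric function of the eigenvalues. From their functional Cauchy--Kubota formulas they deduce that, on the indicator function of a convex body $K$, this functional is a multiple of $V_k(K)$ \cite[Proposition 5.2]{CLM2}.

By work of Fu \cite{FuMA,FuSub} and of Pokorn\'y and Rataj \cite{PR}, the indicator function can be replaced by a \emph{delta-convex} (DC) function, that is, a difference of convex functions. In this way curvature measures are defined for all \emph{locally WDC sets} (see Section \ref{auras}). These include the sets of positive reach and the \emph{DC submanifolds}, which are the sets that are locally, in suitable Cartesian coordinates, graphs of DC maps over open sets. Convex hypersurfaces are DC submanifolds.

\begin{theorem}\label{alex}
Let $A\subset\R^n$ and $B\subset\R^m$ be DC submanifolds. If the length metric of $A$ has curvature locally bounded from below or from above in the sense of Aleksandrov, then every isometry from $A$ onto $B$ preserves curvature measures.
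\end{theorem}

\noindent
Thus an Aleksandrov space that can be realized as a DC submanifold carries canonical curvature measures of all orders. The existence of such measures on Aleksandrov spaces is the subject of conjectures of Alesker \cite{Alesker}. For smoothable spaces with a lower curvature bound, the scalar curvature measure was constructed by Lebedeva and Petrunin \cite{LP}. For convex surfaces in $\R^3$ the result is due to Aleksandrov, and for closed convex hypersurfaces it is also a consequence of rigidity theorems (see \cite{Pogorelov,Senkin,Borisenko}). Theorem \ref{alex} is local and holds in every codimension, so it applies where there is no rigidity.

Both theorems are deduced from the following one. A map on a subset of $\R^n$ is called DC if near each point it is the restriction of a DC map on $\R^n$.

\begin{theorem}\label{wdc}
Let $A\subset\R^n$ and $B\subset\R^m$ be locally WDC, and let $\Psi$ be an isometry between relatively open subsets of $A$ and $B$. If $\,\Psi$ and $\Psi^{-1}$ are DC, then $\Psi$ preserves curvature measures.
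\end{theorem}

\noindent
We do not know whether the assumption on $\Psi$ can be dropped for all WDC sets.

Theorem \ref{wdc} is proved in Section \ref{se:dc}. No curvature tensor is used. We join $A$ to $B$ by linear images of the graph of $\Psi$, a device familiar from the Kneser--Poulsen problem \cite{BC}, and take a Gaussian density for $\zeta$ in \eqref{fiv}. Gaussian representations of intrinsic volumes are well known \cite{Vitale,AT}. The new point is that the derivative along this path vanishes because the graph satisfies an ultrahyperbolic equation. Weyl's principle thus becomes an analogue of \'Asgeirsson's mean value theorem \cite{Asgeirsson}.

In Section \ref{se:reg}, we show that the isometries in Theorems \ref{reach} and \ref{alex} are automatically DC. Related regularity results are due to Lytchak \cite{Lytchak} for shortest paths in sets of positive reach, and to Rataj and Zaj\'{\i}\v{c}ek \cite{RZ} for distance functions on convex hypersurfaces. Section \ref{se:appl} contains applications, among them the continuity of intrinsic volumes under Gromov--Hausdorff convergence with bounded reach.

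\section{Preliminaries}

We use \cite{GMT} for currents and \cite{BBI,BH} for length spaces. The closed Euclidean ball with center $p$ and radius $\delta$ is denoted by $B(p,\delta)$.

\subsection{DC Functions}\label{dcf}
A map is DC if its components are. A DC map $F$ is \emph{controlled} by a convex function $c$ if $c+\langle e,F\rangle$ is convex whenever $|e|\le1$. Every DC map has a control function. A locally DC function on an open convex set is DC, and sums, maxima and compositions of DC maps are DC \cite{Hartman}. We also need two results of Vesel\'y and Zaj\'{\i}\v{c}ek \cite[Lemma 4.8 and Theorem 5.2]{VZ}.

\begin{lemma}[\!\cite{VZ}]\label{vz}
The inverse of a bi-Lipschitz DC bijection of $\,\R^d$ is DC. A continuous map on an open convex set that agrees at each point with one of finitely many DC maps is DC.
\end{lemma}

\subsection{Differential Cycles}
Write $(x,\xi)$ for the points of $\R^N\times\R^N$ and set $\pi(x,\xi):=x$. A locally integral $N$-current is \emph{Lagrangian} if $\sum_a \mathrm d\xi_a\wedge \mathrm dx_a$ vanishes on almost all of its tangent planes. For smooth $f$, let $\DD(f)$ be integration over the graph of $\nabla f$.

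\begin{theorem}[\!\cite{FuMA,PR}]\label{cycle}
For every DC function $f$ on $\R^N$ there is a unique closed Lagrangian current $\DD(f)$ such that $\pi$ is proper on its support and
\[
\DD(f)\big(\phi\d x_1\wedge\dots\wedge \mathrm dx_N\big)=\int_{\R^N}\phi(x,\nabla f(x))\d x
\]
for every test function $\phi$. It is the limit of the currents of the mollifications of $f$, and it is supported in the graph of the Clarke subdifferential $\partial f$.
\end{theorem}

We also need continuity. If the convex functions $g_i,h_i$ converge pointwise to $g,h\colon\R^N\to\R$, then
\begin{equation}\label{cont}
\DD(g_i-h_i)\to\DD(g-h)
\end{equation}
on continuous forms with compact support. Indeed, for smooth convex $g$ and $h$, every minor of order $j$ of $\Hess(g-h)$ is bounded in absolute value by $[\Hess(g+h)]_j$. The local integrals of the latter are bounded in terms of local Lipschitz constants. So the currents in \eqref{cont} have locally bounded masses. The gradients converge almost everywhere, and \eqref{cont} follows from the compactness theorem for integral currents and the uniqueness in Theorem \ref{cycle}.

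\subsection{Curvature Measures as Functional Intrinsic Volumes}\label{auras}
A compact set $A\subset\R^N$ is \emph{WDC} if it has an \emph{aura}. This is a DC function $f\colon\R^N\to[0,\infty)$ with $A=\{f=0\}$ for which there are an open set $W\supset A$ and $r>0$ such that
\begin{equation}\label{aura}
|\xi|\ge r\quad\text{for every }x\in W\setminus A\text{ and }\xi\in\partial f(x).
\end{equation}
A set is \emph{locally WDC} if it coincides with a compact WDC set near each of its points.

By \eqref{aura}, the restriction of $\DD(f)$ to $W\times\{|\xi|<r\}$ is supported over $A$. On $\DD(f)$ the form $\sum_a\xi_a\d x_a$ is the differential of $f\circ\pi$, so it vanishes on this restriction. Since the tangent planes are Lagrangian, they contain the radial vector $(0,\xi)$. Hence the restriction extends uniquely to a closed Lagrangian current $\NN_A$ that is invariant under the dilations $(x,\xi)\mapsto(x,\lambda\xi)$. It is the sum of $A\times\{0\}$ and the cone over the normal cycle of $A$. Its support lies in $A\times\R^N$, and its mass in $\{|\xi|\le\lambda\}$ is $O(\lambda^N)$ as $\lambda\to\infty$. The uniqueness and locality of normal cycles give the following result.

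\begin{theorem}[\!\cite{PR}; see also \cite{FPR}]\label{local}
The current $\NN_A$ does not depend on the aura. If two compact WDC sets coincide in an open set $O$, then their currents coincide in $O\times\R^N$.
\end{theorem}

Define the forms $\omega_k$ by $\bigwedge_{a=1}^N(\mathrm d\xi_a+s\d x_a)=\sum_{k=0}^N s^k\omega_k$. The curvature measure $C_k(A,\beta)$ is $1/\kappa_{N-k}$ times the integral of $\omega_k$ over the part of $\NN_A$ in $\beta\times B^N$. By Theorem \ref{local}, this definition extends to locally WDC sets. If $A$ has positive reach, then $\dist(\cdot,A)$ is an aura and we obtain Federer's measures \cite{Zahle,PR}. Curvature measures commute with rigid motions, and $C_k(\lambda A,\lambda\beta)=\lambda^kC_k(A,\beta)$.

Since $\omega_k$ is homogeneous of degree $N-k$ in $\xi$, we have
\begin{equation}\label{retrieve}
\NN_A\big(\phi(x)\,\zeta(|\xi|)\,\omega_k\big)=\int_{\R^{N-k}}\zeta(|w|)\d w\ \int\phi\d C_k(A,\cdot)
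\end{equation}
for continuous $\phi$ and continuous, rapidly decreasing $\zeta$. If $\phi$ is supported in $W$ and $\zeta$ in $[0,r)$, then $\NN_A$ may be replaced by $\DD(f)$. On the graph of a smooth gradient, $\omega_k=[\Hess f]_{N-k}\d x$. So the left side of \eqref{retrieve} is the localized functional intrinsic volume \eqref{fiv} of the aura. From \eqref{cont} and \eqref{retrieve} we obtain the following result.

\begin{lemma}\label{conv}
Let $A_i$ and $A$ have auras $g_i-h_i$ and $g-h$ that satisfy \eqref{aura} with the same $W$ and $r$. Suppose that the convex functions $g_i,h_i$ converge pointwise to $g,h$ and that all $A_i$ lie in a compact subset of $W$. Then $C_k(A_i,\cdot)$ converges weakly to $C_k(A,\cdot)$.
\end{lemma}

For a positive definite symmetric matrix $g$, let $\rho_g$ be the density of the centered Gaussian measure on $\R^N$ with covariance $g$.

\begin{lemma}\label{gauss}
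If $A\subset\R^N$ is compact and WDC, $L=g^{1/2}$ and $s\in\R$, then
\[
\sum_{k=0}^N\Big(\frac{s}{\sqrt{2\pi}}\Big)^k\int\phi\circ L^{-1}\d C_k(LA,\cdot)=\NN_A\Big(\phi(x)\,\rho_g(\xi)\bigwedge_{a=1}^N\mathrm d(\xi+s\,gx)_a\Big)
\]
for every continuous $\phi$.
\end{lemma}

\begin{proof}
If $g$ is the identity, this is \eqref{retrieve}. If $f$ is an aura of $A$, then $f\circ L^{-1}$ is an aura of $LA$. Hence $\NN_{LA}$ is the image of $\NN_A$ under $(x,\xi)\mapsto(Lx,L^{-1}\xi)$, and the general case follows by pulling back the form.
\end{proof}

\section{Invariance under DC Isometries}\label{se:dc}

We first study graphs of DC maps and the tangent planes of their currents. Then we derive the ultrahyperbolic equation and prove Theorem \ref{wdc}.

\subsection{Graphs}

\begin{lemma}\label{graph}
Let $A\subset\R^n$ be compact and WDC, and let $F\colon\R^n\to\R^m$ be DC. For $0\le\varepsilon\le1$, the set $\Gamma_\varepsilon:=\{(x,\varepsilon F(x))\colon x\in A\}$ is WDC, and
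\[
\lim_{\varepsilon\to0^+}\int\phi(x)\d C_k(\Gamma_\varepsilon,(x,y))=\int\phi\d C_k(A,\cdot)
\]
for every continuous $\phi\colon\R^n\to\R$ and $k\ge0$.
\end{lemma}

\begin{proof}
Let $f,W,r$ be as in \eqref{aura} with $W$ bounded. Let $\Lambda$ be a Lipschitz constant of $F$ on $W$, and set $M:=(\Lambda+1)/r$ and
\[
f_\varepsilon(x,y):=Mf(x)+|y-\varepsilon F(x)|.
\]
If $c$ controls $F$, then $|y-\varepsilon F(x)|+c(x)$ is a supremum of convex functions. So $f_\varepsilon$ is a difference of convex functions that depend continuously on $\varepsilon$.

If $y\ne\varepsilon F(x)$, then the $y$-component of every element of $\partial f_\varepsilon(x,y)$ is a unit vector. If $x\in W\setminus A$, then the $x$-component has length at least $Mr-\Lambda=1$. Thus $f_\varepsilon$ is an aura of $\Gamma_\varepsilon$ that satisfies \eqref{aura} with the set $W\times\R^m$ and the constant $1$. By Lemma \ref{conv}, the measures $C_k(\Gamma_\varepsilon,\cdot)$ converge weakly to $C_k(A\times\{0\},\cdot)$.

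Finally, $\DD(f_0)=\DD(Mf)\times\DD(|\cdot|)$, so $\NN_{A\times\{0\}}=\NN_A\times(\{0\}\times\R^m)$. Since Gaussian densities have integral $1$, Lemma \ref{gauss} shows that $A\times\{0\}$ and $A$ have the same curvature measures.
\end{proof}

\noindent
Taking a ball for $A$, we see that DC submanifolds are locally WDC.

\subsection{Isotropic Planes}
Let $q$ be a symmetric $N\times N$ matrix, where $N\ge2$. We call a linear subspace $T\subset\R^N\times\R^N$ \emph{$q$-isotropic} if $\langle qv,w\rangle=0$ for all $v,w\in\pi(T)$.

\begin{lemma}\label{isotropic}
Let $\Gamma\subset\R^N$ be compact and WDC, and let $O\subseteq\R^N$ be open. Suppose that $\langle q\sigma',\sigma'\rangle=0$ almost everywhere for every Lipschitz curve $\sigma$ in $\Gamma\cap O$. Then almost every tangent plane of $\,\NN_\Gamma$ over $O$ is $q$-isotropic.
\end{lemma}

\begin{proof}
Let $S$ be the rectifiable set carrying $\NN_\Gamma$, and let $T_z$ be its approximate tangent plane at $z$. Fix a linear map $P\colon\R^{2N}\to\R^{N-1}$. For almost every $w$, the slice of $\NN_\Gamma$ by $P$ at $w$ is a closed, locally integral $1$-current. It is carried by the points $z\in S\cap P^{-1}(w)$ with $P(T_z)=\R^{N-1}$, and its tangent line is $T_z\cap\ker P$ almost everywhere \cite[4.3.8]{GMT}.

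The restriction of the slice to almost every ball centered at the origin is a countable sum of Lipschitz curves without cancellation of mass \cite[4.2.25]{GMT}. These curves lie in $\Gamma\times\R^N$, so the assumption applies to the parts of their projections in $O$. By the coarea formula, the following holds for almost every $z\in S\cap\pi^{-1}(O)$: if $P(T_z)=\R^{N-1}$, then $\langle q\pi v,\pi v\rangle=0$ for $v\in T_z\cap\ker P$.

Now let $P$ run through a countable dense set. For each $z$, the lines $T_z\cap\ker P$ so obtained are dense among the lines of $T_z$. The claim follows by continuity and polarization.
\end{proof}

\subsection{An Ultrahyperbolic Equation}
In this part we write $(x,\eta)$ for the coordinates and use subscripts for partial derivatives. Set $\Omega:=\mathrm d\eta_1\wedge\dots\wedge\mathrm d\eta_N$. Let $\Omega_a:=\iota_a\Omega$ and $\Omega_{bc}:=\iota_c\iota_b\Omega$, where $\iota_a$ is contraction with $\partial/\partial\eta_a$.

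\begin{lemma}\label{forms}
For a smooth function $G(x,\eta)$, set
\[
\theta:=\sum_{a,b}q_{ab}\,G_{\eta_b}\,\Omega_a-\sum_{a,b,c}q_{ab}\,G_{x_c}\d x_a\wedge\Omega_{bc}.
\]
On every $q$-isotropic Lagrangian plane,
\[
\sum_{a,b}q_{ab}\d x_b\wedge\Omega_a=0\qquad\text{and}\qquad \mathrm d\theta=\sum_{a,b}q_{ab}\,G_{\eta_a\eta_b}\,\Omega.
\]
\end{lemma}

\begin{proof}
First, let the plane be $T=\{(Hv,v)\colon v\in\R^N\}$. The matrix $H$ is symmetric since $T$ is Lagrangian, and $q$ vanishes on its range. Diagonalizing $H$, we obtain
\begin{equation}\label{HqH}
HqH=0\qquad\text{and}\qquad\tr(qH)=0.
\end{equation}
On $T$, the first form equals $\tr(qH)\,\Omega$ and therefore vanishes.

For a function $u$, set $D_au:=u_{\eta_a}+\sum_eH_{ae}u_{x_e}$. On $T$ we have
\[
\mathrm du\wedge\Omega_a=(D_au)\,\Omega,\qquad \mathrm du\wedge \mathrm dx_a\wedge\Omega_{bc}=(H_{ac}D_bu-H_{ab}D_cu)\,\Omega.
\]
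Hence $\mathrm d\theta$ is $\Omega$ multiplied by
\begin{align*}
&\sum_{a,b}q_{ab}D_aG_{\eta_b}-\sum_{b,c}(Hq)_{cb}D_bG_{x_c}+\tr(qH)\sum_cD_cG_{x_c}\\
&\qquad=\sum_{a,b}q_{ab}G_{\eta_a\eta_b}-\sum_{c,e}(HqH)_{ce}G_{x_cx_e}+\tr(qH)\sum_cD_cG_{x_c},
\end{align*}
because the two terms $\sum_{b,c}(Hq)_{cb}G_{x_c\eta_b}$ cancel. Now use \eqref{HqH}.

A general Lagrangian plane is $T=\{(Xv,Yv)\colon v\in\R^N\}$, where $X^tY=Y^tX$ and $X^tX+Y^tY$ is positive definite. The latter matrix equals $(Y-iX)^t(Y+iX)$, so $\det(Y+\varepsilon X)$ is a non-zero polynomial in $\varepsilon$. For small $\varepsilon\ne0$, the planes $\{(Xv,Yv+\varepsilon Xv)\}$ are therefore of the type already treated, and they have the same projection as $T$. Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\begin{proposition}\label{const}
Let $\Gamma$, $O$ and $q$ be as in Lemma \ref{isotropic}. Let $g_t=g_0+tq$ be positive definite for $0<t<1$, and set $L_t:=g_t^{1/2}$. For every $\phi\in C_c^\infty(O)$ and $k\ge0$, the integral
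\[
\int\phi\circ L_t^{-1}\d C_k(L_t\Gamma,\cdot)
\]
does not depend on $t\in(0,1)$.
\end{proposition}

\begin{proof}
Fix $s\in\R$ and let $Z(t)$ be the expression in Lemma \ref{gauss} for $\Gamma$ and $g_t$. It suffices to show that $Z'(t)=0$.

For given $t$, use the coordinates $x$ and $\eta=\xi+s\,g_tx$. Since $g_t$ is symmetric, this change preserves the symplectic form, and it clearly preserves $\pi$. Set $G:=\phi(x)\rho_{g_t}(\xi)$. At fixed $x$, derivatives with respect to $\xi$ and $\eta$ agree. Gaussian densities satisfy the heat equation
\[
\frac{\partial}{\partial t}\rho_{g_t}=\frac12\sum_{a,b}q_{ab}\frac{\partial^2\rho_{g_t}}{\partial\xi_a\partial\xi_b}.
\]
Since the mass of $\NN_\Gamma$ grows polynomially, we may differentiate under the integral and obtain
\[
Z'(t)=\NN_\Gamma\Big(\frac12\sum_{a,b}q_{ab}G_{\eta_a\eta_b}\,\Omega+s\,G\sum_{a,b}q_{ab}\d x_b\wedge\Omega_a\Big).
\]
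By Lemma \ref{isotropic} and Lemma \ref{forms}, this equals $\frac12\NN_\Gamma(\mathrm d\theta)$. The current is closed, and $\theta$ and $\mathrm d\theta$ decrease rapidly in $\xi$. So a cut-off in $\xi$ gives $\NN_\Gamma(\mathrm d\theta)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{wdc}}
The statement is local, so we may assume that $A$ and $B$ are compact and WDC. Let $\Psi\colon U\to V$ be the isometry and fix $x_0\in U$. Choose open neighborhoods $O_1$ of $x_0$ and $O_2$ of $\Psi(x_0)$ with $A\cap O_1\subseteq U$ and $B\cap O_2\subseteq V$. If they are small, then there are DC maps $F\colon\R^n\to\R^m$ and $\tilde F\colon\R^m\to\R^n$ with $F=\Psi$ on $A\cap O_1$ and $\tilde F=\Psi^{-1}$ on $B\cap O_2$. The sets
\[
\Gamma:=\{(x,F(x))\colon x\in A\}\quad\text{and}\quad\tilde\Gamma:=\{(\tilde F(y),y)\colon y\in B\}
\]
are WDC by Lemma \ref{graph}. In $O:=O_1\times O_2$, both coincide with the graph of $\Psi$.

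On $\R^n\times\R^m$, let $q(x,y):=(-x,y)$ and $g_t(x,y):=((1-t)x,ty)$. If $\sigma=(\sigma_1,\sigma_2)$ is a Lipschitz curve in $\Gamma\cap O$, then $\sigma_1$ and $\sigma_2=\Psi\circ\sigma_1$ have the same length on every interval. Hence $\langle q\sigma',\sigma'\rangle=|\sigma_2'|^2-|\sigma_1'|^2=0$ almost everywhere. By Proposition \ref{const} and Theorem \ref{local}, for $\phi\in C_c^\infty(O)$ the number
\[
I:=\int\phi\circ L_t^{-1}\d C_k(L_t\Gamma,\cdot)=\int\phi\circ L_t^{-1}\d C_k(L_t\tilde\Gamma,\cdot)
\]
is independent of $t\in(0,1)$.

In the notation of Lemma \ref{graph}, we have $L_t\Gamma=\sqrt{1-t}\;\Gamma_\varepsilon$ with $\varepsilon=\sqrt{t/(1-t)}$. Therefore
\[
I=(1-t)^{k/2}\int\phi(x,F(x))\d C_k(\Gamma_\varepsilon,(x,y)).
\]
Let $t\to0^+$ and apply Lemma \ref{graph}. Then argue in the same way with $\tilde\Gamma$ and $t\to1^-$. We obtain
\[
\int\phi(x,F(x))\d C_k(A,x)=I=\int\phi(\tilde F(y),y)\d C_k(B,y).
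\]
Since $\phi\in C_c^\infty(O)$ is arbitrary, $\Psi$ maps $C_k(A,\cdot)$ to $C_k(B,\cdot)$ near $x_0$. \qed

\section{Regularity of Isometries}\label{se:reg}

Let $A$ be a set of positive reach or a DC submanifold, and let $d_A$ be its length metric. Locally, $d_A$ is bi-Lipschitz equivalent to the Euclidean metric. This is clear for DC submanifolds and follows from \eqref{distort} below for sets of positive reach. By the Arzel\`a--Ascoli theorem, nearby points are joined by shortest paths. An isometry between open subsets of two such sets is therefore locally bi-Lipschitz, and it maps sufficiently short shortest paths to shortest paths.

A function $u$ is called \emph{intrinsically semiconvex near} $p\in A$ if it is Lipschitz on a neighborhood of $p$ in $A$ and there is $\lambda\ge0$ such that $u(\gamma(t))+\lambda t^2$ is convex for every unit speed shortest path $\gamma$ in this neighborhood. This property is preserved by isometries. We show that it implies that $u$ is DC.

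\subsection{Sets of Positive Reach}
Let $R>0$ be smaller than the reach of $A$. By \cite[Theorem 1]{BLW},
\begin{equation}\label{distort}
d_A(x,y)\le2R\arcsin\frac{|x-y|}{2R}
\end{equation}
for $x,y\in A$ with $|x-y|<2R$. For a unit speed shortest path $\gamma$ and small $h>0$, this gives $|\gamma(t+h)-\gamma(t-h)|\ge2R\sin(h/R)$. By the parallelogram law,
\[
|\gamma(t+h)+\gamma(t-h)-2\gamma(t)|^2\le4h^2-4R^2\sin^2(h/R)\le4h^4/R^2.
\]
We recover the known fact (cf.\ \cite{Lytchak}) that $\gamma$ is of class $C^{1,1}$ with
\begin{equation}\label{accel}
|\gamma''|\le2/R.
\end{equation}

\begin{proposition}\label{ext1}
If $A\subset\R^n$ has positive reach and $u$ is intrinsically semiconvex near $p\in A$, then $u$ is DC near $p$.
\end{proposition}

\begin{proof}
Set $c(x):=\frac2R|x-p|^2$. On $B(p,R/8)$ this function is $\frac12$-Lipschitz, and by \eqref{accel} we have $(c\circ\gamma)''\ge2/R$ along unit speed shortest paths in this ball. So $c+\langle e,\cdot\rangle$ is convex along these paths whenever $|e|\le1$. After adding a multiple of $c$, we may assume that $u$ is also convex along shortest paths near $p$. Let $\Lambda$ be its Lipschitz constant.

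Set $A':=A\cap B(p,\delta)$ with $\delta>0$ small. By \eqref{distort}, a shortest path with endpoints in $A'$ lies in $B(p,5\delta)$. Since $c$ is convex along it, it lies in $A'$.

Let $\bar x=\sum_{i=1}^l\lambda_ix_i$ be a convex combination of points $x_i\in A'$ with positive weights. Set $b_1:=x_1$. Let $b_i$ be the point at the fraction $\lambda_i/(\lambda_1+\dots+\lambda_i)$ of a shortest path from $b_{i-1}$ to $x_i$, and set $b:=b_l\in A'$. Then $v(b)\le\sum_i\lambda_iv(x_i)$ for every function $v$ that is convex along shortest paths in $A'$. Taking $v=c+\langle e,\cdot\rangle$, we obtain
\[
|b-\bar x|\le\sum_i\lambda_ic(x_i)-c(b).
\]
For any $x\in A'$, we have $c(b)\ge c(x)-\frac12|b-x|$, and hence
\[
\tfrac12|b-x|\le|\bar x-x|+\sum_i\lambda_ic(x_i)-c(x).
\]
Moreover, $u(x)\le u(b)+\Lambda|b-x|\le\sum_i\lambda_iu(x_i)+\Lambda|b-x|$. So $w:=u+2\Lambda c$ satisfies
\begin{equation}\label{jensen}
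w(x)\le\sum_i\lambda_iw(x_i)+2\Lambda\Big|x-\sum_i\lambda_ix_i\Big|.
\end{equation}
For $x\in\R^n$, let $\tilde w(x)$ be the infimum of the right side of \eqref{jensen} over all convex combinations of points of $A'$. Then $\tilde w$ is finite and convex, and $\tilde w=w$ on $A'$ by \eqref{jensen}. Thus $u=\tilde w-2\Lambda c$ on $A'$.
\end{proof}

\subsection{Proof of Theorem \ref{reach}}
Let $\Psi$ be the isometry. By \eqref{accel}, the coordinate functions of $\R^m$ are intrinsically semiconvex near every point of $B$. So the components of $\Psi$ are intrinsically semiconvex near every point of its domain. By Proposition \ref{ext1}, the map $\Psi$ is DC. By symmetry, so is $\Psi^{-1}$, and Theorem \ref{wdc} applies. \qed

\subsection{DC Submanifolds}
A \emph{chart} of a DC submanifold $A$ of dimension $d$ is a parametrization $F(x)=(x,f(x))$ of an open part of $A$, in suitable Cartesian coordinates. Here $x$ ranges over an open ball in $\R^d$, and $F$ is Lipschitz and controlled by a convex function $c$.

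\begin{proposition}\label{ext2}
If $F$ is a chart of a DC submanifold $A$ and $u$ is intrinsically semiconvex near $F(x_0)$, then $u\circ F$ is DC near $x_0$.
\end{proposition}

\begin{proof}
Let $\Lambda$ and $M$ be Lipschitz constants of $u$ and $F$, and let $\lambda$ be the constant of semiconvexity. We show that
\[
w(x):=u(F(x))+32\Lambda\,c(x)+\lambda M^2|x|^2
\]
is convex near $x_0$. Fix $x$ near $x_0$ and a unit vector $e$. For a function $h$, set
\[
\Delta_rh:=\tfrac12\big(h(x+re)+h(x-re)\big)-h(x).
\]
By Schwarz's criterion \cite[Chapter I, (10.7)]{Zygmund}, it suffices to prove that $\limsup_{r\to0^+}r^{-2}\Delta_rw\ge0$.

Set $P(t):=F(x+te)$ and $\bar c(t):=c(x+te)$, and define the non-decreasing function $\sigma(r):=\bar c'_+(r)-\bar c'_-(-r)$. Let $v$ be the mean of $P'$ over $[-r,r]$. Since $c$ controls $F$, we have $|P'-v|\le\sigma(r)$ almost everywhere on $[-r,r]$.

Let $\gamma\colon[-r,r]\to A$ be a constant speed shortest path from $P(-r)$ to $P(r)$. Its speed is at most $M$. By the Cauchy--Schwarz inequality, $\int|\gamma'|^2\le\int|P'|^2$. Since $\gamma'$ also has mean $v$, it follows that
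\[
\int_{-r}^r|\gamma'-v|^2\d t\le\int_{-r}^r|P'-v|^2\d t\le2r\sigma(r)^2.
\]
So both $\gamma(0)$ and $P(0)$ lie within distance $r\sigma(r)$ of $\frac12(P(r)+P(-r))$. The semiconvexity of $u$ along $\gamma$ now gives
\[
\Delta_r(u\circ F)\ge-2\Lambda r\sigma(r)-\lambda M^2r^2.
\]
On the other hand,
\[
\Delta_rc=\frac12\int_0^r\big(\bar c'(t)-\bar c'(-t)\big)\d t\ge\frac r4\,\sigma(r/2).
\]
Therefore
\[
\Delta_rw\ge2\Lambda r\big(4\sigma(r/2)-\sigma(r)\big).
\]
If $\sigma(r)\le4\sigma(r/2)$ for arbitrarily small $r$, we are done. Otherwise, $\sigma(r/2)<\sigma(r)/4$ for all small $r$, which implies $\sigma(r)=O(r^2)$. Then $\Delta_rw\ge-O(r^3)$, and we are done as well.
\end{proof}

\subsection{Distance Coordinates}
The use of distance functions as coordinates is standard in Aleksandrov geometry. The first case of the following proof is taken from Lytchak and Nagano \cite{LN}.

\begin{lemma}\label{coord}
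Let $A$ be a DC submanifold of dimension $d\ge1$ with curvature locally bounded from above or from below, and let $F$ be a chart with $F(x_0)=p$. There are points $p_1,\dots,p_l\in A$ and $\varepsilon>0$ with the following properties.
\begin{enumerate}
\item[(i)] For each $i$, one of the functions $\pm d_A(p_i,\cdot)$ is intrinsically semiconvex near $p$.
\item[(ii)] The map $\Phi:=(d_A(p_i,F(\cdot)))_{i=1}^l$ satisfies $|\Dif\Phi(x)v|\ge\varepsilon|v|$ for almost every $x$ near $x_0$ and every $v\in\R^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\rho>0$ so small that the intrinsic ball of radius $10\rho$ about $p$ is relatively compact in the chart and that the comparison theorems hold in it. Let $\{p_1,\dots,p_l\}$ be a maximal $\delta$-separated subset of $\{\rho\le d_A(p,\cdot)\le2\rho\}$, where $\delta>0$ will be chosen small. Set $d_i:=d_A(p_i,\cdot)$. Property (i) follows from triangle comparison. In the rest of the proof, constants do not depend on $\delta$.

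\emph{Upper bound.} Since $A$ is a topological manifold, geodesics can be extended \cite[II.5.12]{BH}. Let $y\ne z$ be within intrinsic distance $\rho/4$ of $p$. Extend the shortest path from $y$ to $z$ up to a point $z'$ with $d_A(p,z')=3\rho/2$, and choose $i$ with $d_i(z')\le\delta$. For small $\delta$, comparison for the triangle with vertices $y,z',p_i$ gives $d_i(z)\le d_i(y)-\frac12d_A(y,z)$. So $\Phi$ is bi-Lipschitz near $x_0$, which implies (ii).

\emph{Lower bound.} Let $x$ be a point near $x_0$ at which $c$ and $\Phi$ are differentiable. Since $c$ controls $F$, the differential of $F$ exists at $x$ and is continuous there relative to its domain of definition. Estimating by the chord from below and by the image of a segment from above, we obtain
\begin{equation}\label{tangent}
d_A(F(x+v),F(x+v'))=|\Dif F(x)(v-v')|+o(|v|+|v'|).
\end{equation}
Let $T$ be the range of $\Dif F(x)$, and define $e_i\in T$ by $\langle e_i,\Dif F(x)v\rangle=-\Dif\Phi_i(x)v$. By \eqref{tangent}, we have $|e_i|\le1$. Along a shortest path from $F(x)$ to $p_i$, the function $d_i$ decreases at unit rate. So $|e_i|=1$, and $e_i$ is the initial direction of the path. By \eqref{tangent} again, the Aleksandrov angle between two such paths is the Euclidean angle between their initial directions.

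Set $w_i:=d_i(F(x))\,e_i$. Hinge comparison gives $\delta\le d_A(p_i,p_j)\le C|w_i-w_j|$ for $i\ne j$. Suppose that $|\Dif\Phi(x)v|\le\delta|\Dif F(x)v|$ for some $v\ne0$. Then the points $w_i$ lie in a ball of radius $3\rho$ in $T$ and within distance $3\rho\delta$ of a hyperplane of $T$. Hence $l\le C'\delta^{1-d}$. But $l\ge C''\delta^{-d}$ with $C''>0$, by maximality and since $F$ is bi-Lipschitz. For small $\delta$ this is a contradiction. Since $|\Dif F(x)v|\ge|v|$, property (ii) holds with $\varepsilon=\delta$.
\end{proof}

The next lemma is a variant of the inverse function theorem of \cite{VZ}.

\begin{lemma}\label{cancel}
Let $D\subset\R^d$ be an open ball, and let $\Phi\colon D\to\R^l$ be DC with $|\Dif\Phi(x)v|\ge\varepsilon|v|$ for almost every $x$ and every $v$. If $\psi$ is a continuous map from an open set into $D$ and $\Phi\circ\psi$ is locally DC, then $\psi$ is locally DC.
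\end{lemma}

\begin{proof}
Since the statement is local, we may assume that $\Phi_a=g_a-h_a$ with convex Lipschitz functions $g_a,h_a$. Let $D_0$ be the set of points at which all these functions are differentiable and the lower bound holds. It is dense in $D$. Split $D_0$ into finitely many non-empty sets $D_j$ on each of which every $\nabla g_a$ and $\nabla h_a$ varies by less than $\delta$.

Let $g_{a,j}\colon\R^d\to\R$ be the supremum of the tangent affine functions of $g_a$ at the points of $D_j$, and define $h_{a,j}$ in the same way. The DC map $\Phi^j:=(g_{a,j}-h_{a,j})_{a=1}^l$ agrees with $\Phi$ on the closure of $D_j$ in $D$. Choose $x_j\in D_j$, and let $P_j$ be a linear left inverse of $\Dif\Phi(x_j)$ of norm at most $1/\varepsilon$. The map $\Phi^j-\Dif\Phi(x_j)$ is $2\delta\sqrt l$-Lipschitz on $\R^d$. So for small $\delta$, the map $\Theta_j:=P_j\circ\Phi^j$ differs from the identity by a $\frac12$-Lipschitz map. It is therefore a bi-Lipschitz bijection of $\R^d$, and $\Theta_j^{-1}$ is DC by Lemma \ref{vz}.

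Every $x\in D$ lies in the closure of some $D_j$, and then $x=\Theta_j^{-1}(P_j\Phi(x))$. Thus $\psi$ agrees at each point with one of the locally DC maps $\Theta_j^{-1}\circ P_j\circ\Phi\circ\psi$. The second part of Lemma \ref{vz} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{alex}}
The case of dimension $0$ is trivial. Let $\Psi\colon A\to B$ be an isometry. Choose charts $F$ near $p\in A$ and $\tilde F$ near $\Psi(p)$, and set $\psi:=F^{-1}\circ\Psi^{-1}\circ\tilde F$. Let $p_i$ and $\Phi$ be as in Lemma \ref{coord}. Then
\[
\Phi\circ\psi=\big(d_B(\Psi(p_i),\tilde F(\cdot))\big)_{i=1}^l.
\]
By Lemma \ref{coord}\,(i) and Proposition \ref{ext2}, applied to $A$ and to $B$, both $\Phi$ and $\Phi\circ\psi$ are DC near the points in question. By Lemma \ref{coord}\,(ii) and Lemma \ref{cancel}, so is $\psi$. Since $\tilde F^{-1}$ is the restriction of a linear projection, $\Psi^{-1}=F\circ\psi\circ\tilde F^{-1}$ is DC near $\Psi(p)$.

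The curvature bound also holds for $B$, so $\Psi$ is DC by symmetry. Now apply Theorem \ref{wdc}. \qed

\section{Additional Results and Applications}\label{se:appl}

\subsection{Convex Hypersurfaces}
The following is a Theorema Egregium for arbitrary convex bodies.

\begin{corollary}
Let $K,L\subset\R^n$ be convex bodies with interior points, and let $\Psi\colon U\to V$ be an isometry between relatively open subsets of $\,\bd K$ and $\bd L$. If $\,0\le k\le n-1$ and $n-1-k$ is even, then $C_k(K,\beta)=C_k(L,\Psi(\beta))$ for every Borel set $\beta\subseteq U$.
\end{corollary}

\begin{proof}
Convex hypersurfaces have non-negative curvature in the sense of Aleksandrov (see \cite{AKP}). By Theorem \ref{alex}, it suffices to show that
\[
C_k(\bd K,\cdot)=\big(1+(-1)^{n-1-k}\big)\,C_k(K,\cdot)
\]
for $0\le k\le n-1$. For smooth $K$, this follows by adding the local Steiner formulas for the outer and the inner tube.

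In general, let the origin be an interior point of $K$, and let $g+1$ be the gauge function of $K$. Then $\max\{g,0\}$ and $|g|=2\max\{g,0\}-g$ are auras of $K$ and $\bd K$. They satisfy \eqref{aura} outside a small ball about the origin, with $r$ bounded below in terms of the diameter of $K$. By Lemma \ref{conv}, both sides of the formula are weakly continuous in $K$, and it follows by approximation.
\end{proof}

\subsection{Riemannian Manifolds}
Nash \cite{Nash} showed that isometric embeddings of class $C^1$ are extremely flexible. Weyl's formula, however, survives in the class of DC embeddings, which may have creases and corners.

\begin{corollary}
Let $M$ be a smooth Riemannian manifold, and let $\Psi$ be a length-preserving homeomorphism from $M$ onto a DC submanifold $B$ of $\,\R^m$. Then $C_k(B,\cdot)$ is the image under $\Psi$ of the $k$th Lipschitz--Killing curvature measure of $M$. In particular, it is absolutely continuous with respect to the volume measure of $B$.
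\end{corollary}

\begin{proof}
By Nash's embedding theorem, every point of $M$ has a neighborhood that is isometric to a smooth submanifold $A$ of some Euclidean space. Apply Theorem \ref{alex} to $A$ and the corresponding part of $B$, and use Theorem \ref{weyl}.
\end{proof}

\subsection{Gromov--Hausdorff Continuity}
In the last result the dimension is allowed to drop in the limit. It should be compared with the conjectures in \cite{Alesker}, where a lower bound on the curvature takes the place of the bound on the reach.

\begin{corollary}
Let $A_i\subset\R^n$ be compact, connected sets of uniformly bounded diameter and of reach at least $R>0$. If the spaces $(A_i,d_{A_i})$ converge to a compact metric space $X$ in the Gromov--Hausdorff sense, then $V_k(A_i)$ converges for every $k$. The limit depends only on $X$.
\end{corollary}

\begin{proof}
After translations, every subsequence has a further subsequence that converges in the Hausdorff metric to a compact, connected set $A$. By \cite[4.13 and 5.9]{Federer}, the set $A$ has reach at least $R$, and $V_k(A_i)\to V_k(A)$ along this subsequence.

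Let $\delta_i<R/2$ be the Hausdorff distance between $A_i$ and $A$. The nearest point maps $A_i\to A$ and $A\to A_i$ increase lengths at most by the factor $R/(R-\delta_i)$ \cite[4.8]{Federer}. By \eqref{distort}, their compositions move points by an intrinsic distance $O(\delta_i)$. Since $(A,d_A)$ has finite diameter, $(A_i,d_{A_i})$ converges to $(A,d_A)$ in the Gromov--Hausdorff sense. So $(A,d_A)$ is isometric to $X$, and by Theorem \ref{reach} the number $V_k(A)$ is determined by $X$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AT} R. J. Adler and J. E. Taylor, \emph{Random Fields and Geometry}, Springer, 2007.
\bibitem{Alesker} S. Alesker, Some conjectures on intrinsic volumes of Riemannian manifolds and Alexandrov spaces, Arnold Math. J. 4 (2018), 1--17.
\bibitem{AKP} S. Alexander, V. Kapovitch and A. Petrunin, An optimal lower curvature bound for convex hypersurfaces in Riemannian manifolds, Illinois J. Math. 52 (2008), 1031--1033.
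\bibitem{Asgeirsson} L. \'Asgeirsson, \"Uber eine Mittelwertseigenschaft von L\"osungen homogener linearer partieller Differentialgleichungen 2.~Ordnung mit konstanten Koeffizienten, Math. Ann. 113 (1937), 321--346.
\bibitem{BC} K. Bezdek and R. Connelly, Pushing disks apart: the Kneser--Poulsen conjecture in the plane, J. Reine Angew. Math. 553 (2002), 221--236.
\bibitem{BLW} J.-D. Boissonnat, A. Lieutier and M. Wintraecken, The reach, metric distortion, geodesic convexity and the variation of tangent spaces, J. Appl. Comput. Topol. 3 (2019), 29--58.
\bibitem{Borisenko} A. A. Borisenko, Rigidity of closed convex hypersurfaces in multidimensional spaces of constant curvature, J. Math. Phys. Anal. Geom. (2025).
\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.
\bibitem{BK} L. Br\"ocker and M. Kuppe, Integral geometry of tame sets, Geom. Dedicata 82 (2000), 285--323.
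\bibitem{BBI} D. Burago, Y. Burago and S. Ivanov, \emph{A Course in Metric Geometry}, Amer. Math. Soc., 2001.
\bibitem{CMS} J. Cheeger, W. M\"uller and R. Schrader, On the curvature of piecewise flat spaces, Comm. Math. Phys. 92 (1984), 405--454.
\bibitem{CLM1} A. Colesanti, M. Ludwig and F. Mussnig, The Hadwiger theorem on convex functions, I, Geom. Funct. Anal. 34 (2024), 1839--1898.
\bibitem{CLM2} A. Colesanti, M. Ludwig and F. Mussnig, The Hadwiger theorem on convex functions, II: Cauchy--Kubota formulas, arXiv preprint (2021).
\bibitem{Federer} H. Federer, Curvature measures, Trans. Amer. Math. Soc. 93 (1959), 418--491.
\bibitem{GMT} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem{FuMA} J. H. G. Fu, Monge--Amp\`ere functions I, Indiana Univ. Math. J. 38 (1989), 745--771.
\bibitem{FuSub} J. H. G. Fu, Curvature measures of subanalytic sets, Amer. J. Math. 116 (1994), 819--880.
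\bibitem{FPR} J. H. G. Fu, D. Pokorn\'y and J. Rataj, Kinematic formulas for sets defined by differences of convex functions, Adv. Math. 311 (2017), 796--832.
\bibitem{FuWannerer} J. H. G. Fu and T. Wannerer, Riemannian curvature measures, Geom. Funct. Anal. 29 (2019), 343--381.
\bibitem{Hartman} P. Hartman, On functions representable as a difference of convex functions, Pacific J. Math. 9 (1959), 707--713.
\bibitem{LP} N. Lebedeva and A. Petrunin, Curvature tensor of smoothable Alexandrov spaces, Geom. Topol. 28 (2024), 3869--3907.
\bibitem{Lytchak} A. Lytchak, Almost convex subsets, Geom. Dedicata 115 (2005), 201--218.
\bibitem{LN} A. Lytchak and K. Nagano, Geodesically complete spaces with an upper curvature bound, Geom. Funct. Anal. 29 (2019), 295--342.
\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954), 383--396.
\bibitem{Pogorelov} A. V. Pogorelov, \emph{Extrinsic Geometry of Convex Surfaces}, Amer. Math. Soc., 1973.
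\bibitem{PR} D. Pokorn\'y and J. Rataj, Normal cycles and curvature measures of sets with d.c. boundary, Adv. Math. 248 (2013), 963--985.
\bibitem{RZ} J. Rataj and L. Zaj\'{\i}\v{c}ek, Properties of distance functions on convex surfaces and applications, Czechoslovak Math. J. 61 (2011), 247--269.
\bibitem{Schneider} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge Univ. Press, 2014.
\bibitem{Senkin} E. P. Sen'kin, Rigidity of convex hypersurfaces (Russian), Ukrain. Geom. Sb. 12 (1972), 131--152.
\bibitem{VZ} L. Vesel\'y and L. Zaj\'{\i}\v{c}ek, Delta-convex mappings between Banach spaces and applications, Dissertationes Math. 289 (1989).
\bibitem{Vitale} R. A. Vitale, The Wills functional and Gaussian processes, Ann. Probab. 24 (1996), 2172--2178.
\bibitem{Weyl} H. Weyl, On the volume of tubes, Amer. J. Math. 61 (1939), 461--472.
\bibitem{Zahle} M. Z\"ahle, Integral and current representation of Federer's curvature measures, Arch. Math. 46 (1986), 557--567.
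\bibitem{Zygmund} A. Zygmund, \emph{Trigonometric Series}, Vol.~I, 2nd ed., Cambridge Univ. Press, 1959.
\end{thebibliography}

\end{document}
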